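# A square root law for the mixing time of lamplighter chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the total variation mixing time of random walk on $\mathbf Z_2\wr G$, up to a factor $1+o(1)$, for every sequence of base graphs whose cover time is concentrated. The walk mixes when, in every (possibly weighted) family $\mathcal A$ of sets of vertices, fewer than $\sqrt{|\mathcal A|}$ sets remain untouched. An equivalent formula is given in terms of the Gaussian free field. Under a nondegeneracy assumption we then evaluate the threshold from the expected hitting times of $G$. For vertex transitive graphs the answer is a one-dimensional variational problem. The known thresholds for complete graphs, locally transient graphs, planar tori and thin tori are special cases.

## 1. Introduction

Let $G=(V,E)$ be a finite connected graph and let $X$ be lazy random walk on $G$, with kernel $p$ and stationary law $\pi$. Edge weights are allowed, so $p$ may be any irreducible reversible kernel with $p(x,x)\ge1/2$. Write $\tau(x)$ for the hitting time of $x$ and
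$$\mathcal L(t)=\{x:\tau(x)>t\}$$
for the *uncovered set*. Put
$$\tau_{\rm cov}=\max_x\tau(x),\qquad T_{\rm cov}(G)=\mathbf E_\pi\tau_{\rm cov},\qquad T_{\rm hit}(G)=\max_{x,y}\mathbf E_y\tau(x).$$
By a theorem of Aldous [1], the cover time of a sequence $(G_n)$ is concentrated exactly when $T_{\rm hit}(G_n)=o(T_{\rm cov}(G_n))$.

The *lamplighter walk* on $G^\diamond=\mathbf Z_2\wr G$ records the position of $X$ together with a lamp, on or off, at each vertex. When $X$ steps from $x$ to $y$, the lamps at $x$ and $y$ are reset by fair coins. Let $T_{\rm mix}(\varepsilon;G^\diamond)$ be the first time at which this chain is within total variation distance $\varepsilon$ of stationarity from every initial state. If all lamps start off, then at time $t\ge1$ they are off on $\mathcal L(t)$ and uniform elsewhere. The mixing time is thus governed by whether $\mathcal L(t)$ can be detected among fair coin flips.

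Häggström and Jonasson [11] treated the complete graph and the cycle. Peres and Revelle [20] showed that, for vertex transitive graphs with concentrated cover time, the mixing time lies asymptotically between $\frac12T_{\rm cov}$ and $T_{\rm cov}$, and that $\mathbf Z_n^2$ attains the upper end. Miller and Peres [16] proved that the lower end is attained under a local transience hypothesis and a connectivity hypothesis, in particular by $\mathbf Z_n^d$ for $d\ge3$. Their criterion was applied to fractals in [6]. Dembo, Ding, Miller and Peres [5] found every intermediate constant among the thin tori $\mathbf Z_n^2\times\mathbf Z_{a\log n}$. Each of these thresholds was obtained from the geometry of a particular class of graphs. This article answers the general question:

*Given the base graph, at what time does the lamplighter walk mix?*

A *weight system* is a vector $w=(w_A)$ of nonnegative numbers, indexed by the nonempty sets $A\subseteq V$, with $\sum_Aw_A^2=1$. Define
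$$w[S]=\sum_{\emptyset\ne A\subseteq S}w_A,\qquad \tau_w=\min\{t:w[\mathcal L(t)]<1\},\qquad T_*(G)=\sup_w\mathbf E_\pi\tau_w .$$
If $w$ is uniform on a family $\mathcal A$, then $\tau_w$ is the first time at which fewer than $\sqrt{|\mathcal A|}$ members of $\mathcal A$ are untouched by the walk. For the family of singletons this is the $\sqrt{|V|}$ rule of [11, 20].

There is a Gaussian counterpart of $T_*$. Green's function
$$Z(x,y)=\sum_{t\ge0}\Big(\frac{p^t(x,y)}{\pi(y)}-1\Big)=\mathbf E_\pi\tau(x)-\mathbf E_y\tau(x)$$
is symmetric and positive semidefinite [2, Chapters 2 and 3]. The centered Gaussian vector $\eta$ with covariance $Z$ is the *Gaussian free field* on $G$. Let
$$h_w(\eta)=\max\{h:w[\{\eta\ge h\}]\ge1\},\qquad \Lambda(G)=\sup_w\mathbf E\,h_w(\eta).$$
Our main result is the following.

**Theorem 1.1.** *If $T_{\rm hit}(G_n)=o(T_{\rm cov}(G_n))$, then for every $\varepsilon\in(0,1)$,*
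$$T_{\rm mix}(\varepsilon;G_n^\diamond)=(1+o(1))\,T_*(G_n)=(1+o(1))\,\tfrac12\Lambda(G_n)^2 .$$
*This time lies between $(\frac12-o(1))T_{\rm cov}(G_n)$ and $(1+o(1))T_{\rm cov}(G_n)$.*

Nothing is assumed about degrees, symmetry or transience. The theorem is the lamplighter analogue of the formula $T_{\rm cov}=(1+o(1))\frac12(\mathbf E\max\eta)^2$, which Zhai [21] proved under the same hypothesis, following [8] and [7].

Our second result computes the threshold from hitting times. Let
$$B(x,r)=\{y:\mathbf E_y\tau(x)\le r\},\qquad r_x(m)=\min\{r:|B(x,r)|\ge m\}.$$
For $x\in U\subseteq V$ and $1\le m\le|V|$, let $\Gamma_m(x,U)$ be the supremum of $(\int_0^\infty\beta)^2$ over functions $\beta\ge0$ such that
$$\int_r^\infty\beta^2\le\log\frac{|U|}{|U\cap B(x,r)|}\qquad\text{for all } r\ge0,\tag{1.1}$$
$$\int_0^r\beta^2\le\frac12\log|U\cap B(x,r)|\qquad\text{for some $r$ with } |B(x,r)|\ge m.\tag{1.2}$$
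Set
$$\Gamma_m(G)=\max_{\emptyset\ne U\subseteq V}\ \operatorname*{med}_{x\in U}\ \Gamma_m(x,U),$$
where med is the lower median. Informally, $\beta$ describes how the square root of the local time decreases as one approaches $x$. Condition (1.1) says that this behavior occurs at some point of $U$. Condition (1.2) says that it leaves more uncovered points in some ball than the square root of its volume.

**Assumption 1.2.** We have $|V_n|\to\infty$, and:

1. $T_{\rm cov}(G_n)\ge c\,T_{\rm hit}(G_n)\log|V_n|$ for some $c>0$;
2. for each $K>1$, $\ \max_x\big[r_x(K\log|V_n|)-r_x(K^{-1}\log|V_n|)\big]=o(T_{\rm hit}(G_n))$.

Part (1) says that Matthews' upper bound on the cover time has the right order. Part (2) excludes balls whose volume stays of order $\log|V_n|$ over a macroscopic range of radii.

**Theorem 1.3.** *Suppose that $T_{\rm hit}(G_n)=o(T_{\rm cov}(G_n))$, and let $m_\pm\in[1,|V_n|]$ satisfy $m_-/\log|V_n|\to0$ and $m_+/\log|V_n|\to\infty$. Then for every $\varepsilon\in(0,1)$,*
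$$\Gamma_{m_+}(G_n)-o(T_{\rm hit}\log|V_n|)\le T_{\rm mix}(\varepsilon;G_n^\diamond)\le\Gamma_{m_-}(G_n)+o(T_{\rm hit}\log|V_n|).\tag{1.3}$$
*Under Assumption 1.2,*
$$T_{\rm mix}(\varepsilon;G_n^\diamond)=(1+o(1))\,\Gamma_{\log|V_n|}(G_n).$$
*If the graphs are vertex transitive, $\Gamma_m(G_n)$ may be replaced throughout by $\Gamma_m(x,V_n)$, for any vertex $x$.*

**Remark 1.4.** Unlike Theorem 1.1, the explicit formula does not cover every graph. Without part (1) of Assumption 1.2, the error in (1.3) may exceed the main term. Without part (2), the mixing time can lie strictly between the two bounds, as the last example of Section 2 shows.

### Outline

Section 2 contains examples, and Section 3 collects general tools. There we observe that, by duality, $T_*$ is the time at which the second moment bound of Miller and Peres [16, Proposition 3.2] succeeds when it is truncated optimally. The substance of Theorem 1.1 is that this method is always sharp.

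We prove sharpness without constructing a test. If $w[\mathcal L(t)]\ge1$, one can sample $A\subseteq\mathcal L(t)$ in such a way that the entropy of $A$ is, up to a constant, at least twice the information $A$ carries about the walk. After passing to the free field and lowering the level slightly, hypercontractivity improves the factor two to a larger constant. In Section 4 we prove that no undetectable level set of a Gaussian field has such a subset. Theorem 1.1 follows in Section 5.

Theorem 1.3 is proved in Section 6. The key fact is that hitting time balls in an arbitrary graph overlap like balls in a tree, up to bounded multiplicity (Lemma 6.2). Condition (1.1) is modeled on the continuous random energy model [4]. Testing for a surplus of off lamps in some ball, and classifying points by their behavior across scales, are ideas used in [5] for thin tori. We close with some questions.

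## 2. Examples

### Locally transient graphs

**Corollary 2.1.** *Suppose that $|V_n|\to\infty$, that Assumption 1.2(1) holds, and that for each $\delta>0$,*
$$\max_x|\{y:Z(x,y)\ge\delta T_{\rm hit}\}|=o(\log|V_n|).$$
*Then $T_{\rm mix}(\varepsilon;G_n^\diamond)=(\frac12+o(1))T_{\rm cov}(G_n)$.*

*Proof.* Only the upper bound is needed. Use $T_{\rm hit}$ as the unit of time, and put $N=\log|V_n|$ and $z_x=Z(x,x)$. Fix $\delta$, let the integer $m=o(N)$ exceed the cardinalities above, and let $U$ attain $\Gamma_m(G_n)$. We may assume $|U|>m/\delta$, since $\Gamma_m(x,U)\le\log|U|$.

The average of $Z^+$ over $U\times U$ is at most $2\delta$. As $Z$ is positive semidefinite, the same holds for $Z^-$. Hence three quarters of the $x\in U$ satisfy $|U\cap B(x,z_x+16\delta)|\ge|U|/2$. Moreover, (1.2) can hold only with $r>z_x-\delta$. Splitting $\int\beta$ at $z_x-\delta$ and $z_x+16\delta$ and applying Cauchy–Schwarz, we obtain for these $x$
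$$\Gamma_m(x,U)\le\tfrac12z_x\log|U|+O(\sqrt\delta N).$$
So a quarter of the $x\in U$ have $z_x\log|U|\ge2\Gamma_m(G_n)-O(\sqrt\delta N)$. Among them we can greedily choose $|U|/(4m)$ points with $Z(x,y)<\delta$, that is, $\mathbf E_y\tau(x)>z_x-\delta$, for all distinct pairs. Matthews' lower bound [13, Proposition 11.4] gives $T_{\rm cov}\ge2\Gamma_m(G_n)-O(\sqrt\delta N)$. Now apply (1.3). ∎

The corollary covers $K_n$, where $Z$ is negative off the diagonal. It also covers all graphs satisfying the transience assumption of [16]. Indeed, that assumption gives $T_{\rm hit}=O(|V_n|)$ and bounds the number of $y$ with $Z(x,y)\ge\delta|V_n|$, while $T_{\rm cov}\ge c|V_n|\log|V_n|$ by [10]. So the connectivity assumption of [16] can be dropped, and we obtain the unified treatment requested in its Question 4.

Question 3 of [16] has a positive answer for bounded degree graphs. Suppose that $\sum_{t\le T_{\rm rel}}p^t(x,y)\le\rho(\operatorname{dist}(x,y))$, where $T_{\rm rel}$ is the relaxation time and $\rho$ decreases to zero. The spectral decomposition gives
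$$\sum_{t\ge s}\big(p^t(x,x)-\pi(x)\big)\le2\sum_{s\le t\le s+T_{\rm rel}}p^t(x,x)\le2\,\mathbf E_x\,\rho(\operatorname{dist}(X(s),x)).$$
With $s=0$ this shows $T_{\rm hit}=O(|V_n|)$. The right side tends to zero as $n\to\infty$ and then $s\to\infty$, since $p^s(x,y)=O(s^{-1/2}+|V_n|^{-1})$. The kernel $\sum_{t\ge s}(p^t(x,y)/\pi(y)-1)$ is positive semidefinite, and it dominates $Z(x,y)$ when $\operatorname{dist}(x,y)\ge s$. Hence Corollary 2.1 applies.

### Planar and thin tori

Suppose that the $G_n$ are vertex transitive and that, for some $b\in[0,1]$,
$$\frac{r_x(m)}{T_{\rm hit}}=b+(1-b)\frac{\log m}{\log|V_n|}+o(1)\qquad\text{whenever } m\to\infty .$$
Then Assumption 1.2 holds, with part (1) following from Matthews' lower bound. Impose (1.2) at a radius $r$ where the ball has volume $|V_n|^s$. By Cauchy–Schwarz, the best $\beta$ is constant on $[0,r]$ and on $[r,T_{\rm hit}]$, and this choice satisfies (1.1) in the limit. Therefore
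$$\frac{T_{\rm mix}(\varepsilon;G_n^\diamond)}{T_{\rm hit}\log|V_n|}\longrightarrow\max_{0\le s\le1}\Big[(1-s)\sqrt{1-b}+\sqrt{\tfrac s2\big(b+(1-b)s\big)}\Big]^2 .$$
Writing $b=2\phi/(1+2\phi)$, the limit equals $\big(1+(1-2^{-1/2})\phi\big)^2/(1+2\phi)$ for $\phi\le1+\sqrt2$, and $1/2$ otherwise. By standard resistance estimates (compare [5, Section 2]), $\mathbf Z_n^2$ is of this type with $b=0$, and so are the thin tori, with $\phi$ the parameter of [5]. We recover the thresholds of [20] and [5], including the phase transition at $\phi=1+\sqrt2$.

### Cliques of logarithmic size

Take $n$ cliques of size $k\sim c\log n$. A non-lazy step goes to a uniform vertex of the whole graph with probability $n^{-2}$, and otherwise to a uniform vertex of the current clique. With high probability every clique is covered during the first visit to it. After Poissonization, the uncovered set at time $\alpha T_{\rm cov}$ is therefore sandwiched between two sets $L$ that contain each clique independently with probability $u=n^{-\alpha+o(1)}$. For every $w$,
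$$(\mathbf E\,w[L])^2\le\sum_{A\neq\emptyset}\mathbf P[A\subseteq L]^2=\big(1+u^2(2^k-1)\big)^n-1,$$
which tends to zero if $2\alpha>1+c\log2$. If instead $2\alpha<1+c\log2$ and $\alpha<1$, then more than $\sqrt{|\mathcal A|}$ members of the family $\mathcal A$ of nonempty subsets of cliques are untouched. By Theorem 1.1, the threshold is
$$\min\Big\{1,\frac{1+c\log2}{2}\Big\}\,T_{\rm cov}.$$
The two bounds in (1.3) are $\frac12T_{\rm cov}$ and $T_{\rm cov}$.

## 3. Preliminary estimates

We usually omit the index $n$, and write whp for "with probability $1-o(1)$". Entropy, mutual information and relative entropy are denoted by $H$, $I$ and $\mathrm{KL}$, and $H_2$ is the binary entropy function. We use three groups of standard facts.

First, $Z(x,x)\le T_{\rm hit}$. So if $F$ is 1-Lipschitz for the supremum norm, as $h_w$ is, Gaussian concentration gives
$$\mathbf P\big[\pm(F(\eta)-\mathbf EF(\eta))\ge a\big]\le e^{-a^2/(2T_{\rm hit})}.\tag{3.1}$$

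Second, for probability measures $\mu,\mu'$ and a function $F$,
$$\mu(F)\le\mathrm{KL}(\mu\|\mu')+\log\mu'(e^F).\tag{3.2}$$
Gibbs' inequality states that $H(A)\le\mathbf E\log(1/m_A)$ for every subprobability vector $(m_a)$. Consequently, suppose that a pair $(A,\zeta)$ has density at most $Cm_a^u$, with $u>0$, with respect to counting measure times a probability measure $\gamma$. Then
$$\mathbf E\,\mathrm{KL}\big(\operatorname{law}(\zeta\mid A)\,\|\,\gamma\big)\le(1-u)H(A)+\log C.\tag{3.3}$$

Third, let $P_\rho$ be the noise operator with correlation $\rho\in(0,1)$, on the uniform cube or on a Gaussian space. For $f,g\ge0$,
$$\|P_\rho f\|_2\le\|f\|_{1+\rho^2},\qquad \mathbf E[f\,P_\rho g]\ge\|f\|_{1-\rho}\,\|g\|_{1-\rho}.\tag{3.4}$$
These are hypercontractivity [18] and reverse hypercontractivity [3, 17]. If $0\le f\le1$, then $\|f\|_{1-\rho}\ge(\mathbf Ef)^{1/(1-\rho)}$.

We encode lamp configurations as $\xi\in\{\pm1\}^V$, with $+1$ meaning off, and let $\nu$ be the uniform law. For $S\subseteq V$, let $\mu_S^\theta$ be the product law whose coordinates have mean $\theta$ on $S$ and mean $0$ elsewhere. The law $\mu_S=\mu_S^1$ has density
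$$\frac{d\mu_S}{d\nu}(\xi)=\prod_{v\in S}(1+\xi_v)=\sum_{A\subseteq S}\prod_{v\in A}\xi_v.\tag{3.5}$$
For a random set $L$, put $\operatorname{tv}(L)=\|\mathbf E\mu_L-\nu\|_{\rm TV}$.

**Lemma 3.1.** *For any coupling of $L$ and $L'$, we have $\operatorname{tv}(L)\ge\operatorname{tv}(L')-\mathbf P[L'\not\subseteq L]$.*

*Proof.* By (3.5), the density of $\mathbf E\mu_{L'}$ is increasing in $\xi$. So $\operatorname{tv}(L')=\mathbf E\mu_{L'}(F)-\nu(F)$ for an increasing event $F$. For such an event, $\mu_S(F)$ is increasing in $S$. ∎

**Lemma 3.2.** *Suppose that $\mathbf P[w[L]\ge1]\le\kappa$ for every weight system $w$. Then there is $\psi:2^V\to[0,1]$ such that*
$$\mathbf E\psi(L)\ge1-\kappa,\qquad\sum_{A\ne\emptyset}\mathbf E[\psi(L);A\subseteq L]^2\le1 .$$
*Moreover, $\operatorname{tv}(L)\le\frac12+\kappa$.*

*Proof.* Consider the bilinear form $\mathbf E[\psi(L)w[L]]$, where $\psi$ ranges over $[0,1]$-valued functions with $\mathbf E\psi(L)\ge1-\kappa$, and $w$ over nonnegative vectors with $\|w\|_2\le1$. For each $w\neq0$, the choice $\psi(S)=\mathbf 1\{w[S]<\|w\|_2\}$ makes the form at most $1$. By the minimax theorem, one $\psi$ does so for all $w$. This is the first claim.

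By (3.5) and Parseval's identity, $\mathbf E[\psi(L)\mu_L]$ is within $\ell^1$ distance $1$ of $(\mathbf E\psi(L))\nu$. The remaining mass is at most $\kappa$, which gives the second claim. ∎

**Lemma 3.3.** *Let $X$ start at any $x=x_n$, let $t/T_{\rm hit}\to\infty$, and fix $\delta\in(0,1)$.*

1. *There is a coupling in which $\mathcal L(t)\supseteq\{\eta\ge(1+\delta)\sqrt{2t}\}$ whp.*
2. *There is a coupling of $X$ with two free fields $\eta,\eta'$, where $\eta'$ is independent of $X$, in which whp*
$$\eta_v\ge(1-\delta)\sqrt{2t}-|\eta'_v|\qquad\text{for all } v\in\mathcal L(t).$$

*Proof.* Run $X$ with a rate one Poisson clock until it has spent time $u\pi(x)$ at $x$. Let $\pi(v)\ell_v$ be the time spent at $v$ by then. The fields $\varphi=\eta_x-\eta$ and $\varphi'=\eta'_x-\eta'$ are free fields pinned at $x$, for the conductances $\pi(y)p(y,z)$. The generalized second Ray–Knight theorem [9] states that, with $\varphi'$ independent of $\ell$,
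$$\ell+\tfrac12\varphi'^2\ \overset{\rm law}{=}\ \tfrac12\big(\varphi+\sqrt{2u}\big)^2 .$$
By the theorem of Lupu [15] and Zhai [21, Theorem 3.1], the vector $\sqrt{2\ell}$ is stochastically dominated by $(\varphi+\sqrt{2u})^+$.

The identity gives $\mathbf E\ell_v=u$ and $\operatorname{Var}\ell_v=2u\,\mathbf E\varphi_v^2\le4uT_{\rm hit}$. So if $u/T_{\rm hit}\to\infty$, the elapsed time $\sum_v\pi(v)\ell_v$ and the number of steps are both $(1+o(1))u$ in probability. Also $|\eta_x|+|\eta'_x|=o(\sqrt t)$ in probability. Part (1) follows from the domination with $u=(1+\delta)t$. Part (2) follows by coupling the two sides of the identity with $u=(1-\delta)t$. ∎

The next lemma turns a weak total variation bound into an entropy bound. This use of reverse hypercontractivity follows Liu, van Handel and Verdú [14].

**Lemma 3.4.** *If $\operatorname{tv}(L)\le1-c$, there is a family $\mathcal G$ of sets with $\mathbf P[L\in\mathcal G]\ge c/2$ and the following property. If $L'$ takes values in $\mathcal G$ and its law is at most $C$ times that of $L$, then for all $\theta\in(0,1)$,*
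$$\mathrm{KL}\big(\mathbf E\mu^\theta_{L'}\,\|\,\nu\big)\le\log C+\frac{\log(2/c)}{1-\theta}.$$

*Proof.* Let $\mu=\mathbf E\mu_L$ and $\phi=\min\{1,\nu/\mu\}$. Then $\mu(\phi)\ge c$ and $\phi\mu\le\nu$. The family $\mathcal G=\{S:\mu_S(\phi)\ge c/2\}$ has probability at least $c/2$.

Let $F$ be the density of $\mathbf E\mu^\theta_{L'}$. For $S\in\mathcal G$, let $F_S$ be obtained from $F$ by integrating out the coordinates in $S$ under $\mu_S^\theta$. On configurations equal to $+1$ on $S$, we have $P_\theta F=P_\theta F_S$. By (3.4) on $\{\pm1\}^{V\setminus S}$ and Jensen's inequality,
$$\mu_S(\phi\,P_\theta F)\ge(c/2)^{1/(1-\theta)}\|F_S\|_{1-\theta}\ge(c/2)^{1/(1-\theta)}\exp\big(\mu_S^\theta(\log F)\big).$$
Take logarithms and average over $S=L'$. The result follows from Jensen's inequality and the bound $\mathbf E\mu_{L'}(\phi P_\theta F)\le C\nu(P_\theta F)=C$. ∎

## 4. Entropy of subsets of a level set

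In this section $\gamma$ is any centered Gaussian law on $\mathbf R^V$ whose covariance $Z$ satisfies $0<Z(v,v)\le\sigma^2$. The field $\zeta$ below need not have law $\gamma$.

**Proposition 4.1.** *For each $\varepsilon>0$ there are $\theta,\delta\in(0,1)$ and $K_0$ with the following property. Let $K\ge K_0$ and $h\in\mathbf R$. Let $A\subseteq V$ and $\zeta\in\mathbf R^V$ be random, with*
$$\mathbf P[\zeta_v<h\mid A]\le\delta\qquad\text{on }\{v\in A\},\text{ for every } v.\tag{4.1}$$
*Put $L=\{\zeta\ge h-K\sigma\}$ and, given $(A,\zeta)$, let $Y$ have law $\mu_L^\theta$. Set*
$$D=\mathbf E\,\mathrm{KL}\big(\operatorname{law}(\zeta\mid A)\,\|\,\gamma\big),\qquad D_Y=\mathrm{KL}\big(\operatorname{law}(Y)\,\|\,\nu\big).$$
*Then $H(A)\le(2+\varepsilon)(D+D_Y)$.*

We reveal $A$ one vertex at a time. Vertices that are unlikely to belong to $A$ are handled by a second moment estimate conditional on $Y$. Among the likely ones, we describe cheaply a subset of $L$ that contains almost all of $A$. The lamps on this subset are biased, and their relative entropy pays for the remaining entropy of $A$. The description uses the perceptron argument [19], in the spirit of the container method [12].

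*Proof.* Assume $D<\infty$ and put $\Sigma=H(A)+D+D_Y$. It suffices to show, for small $\varepsilon$, that $H(A)\le2D+D_Y+O(\varepsilon)\Sigma$ with an absolute implied constant. We will choose $\theta,R,\alpha,\kappa$ and finally $K_0,\delta$, in this order, depending only on $\varepsilon$.

Let $k(\theta)=\log2-H_2(\frac{1+\theta}2)$, and choose $\theta$ so that $\log2\le(1+\varepsilon)\theta k(\theta)$. Give the vertices independent uniform labels in $[0,1]$, let $O$ be the set of vertices with label at most $\theta$, and put $Y'=(O,Y|_O)$. Then
$$I(A;Y')+I(A;\zeta\mid Y')=I(A;\zeta)\le D.\tag{4.2}$$

*Step 1: the posterior second moment.* We claim that
$$\sum_v\mathbf E\big[\mathbf P[v\in L\mid A,Y']^2\big]\le C_\theta\Sigma,\qquad C_\theta=\frac8{\theta^2(1-\theta)}.\tag{4.3}$$
We have $\mathbf E\,\mathrm{KL}(\operatorname{law}(Y\mid A)\|\nu)=I(A;Y)+D_Y\le\Sigma$. Expand the left side by the chain rule, in increasing order of the labels. By Pinsker's inequality, the term for $v$ is at least half the square of the conditional mean of $Y_v$.

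With probability $1-\theta$ the label of $v$ exceeds $\theta$. In that case the conditioning includes $\mathcal F_v=\sigma(A,O\setminus v,Y|_{O\setminus v})$. Writing $l_v=\mathbf P[v\in L\mid\mathcal F_v]$, so that $\mathbf E[Y_v\mid\mathcal F_v]=\theta l_v$, we get from Jensen's inequality
$$\tfrac12(1-\theta)\theta^2\sum_v\mathbf E\,l_v^2\le\Sigma .$$
By Bayes' rule, also observing $Y_v$ multiplies $l_v$ by at most $2$. This proves (4.3).

Now fix a deterministic order on $V$, write $A_{<v}$ for the part of $A$ before $v$, and set
$$a_v=\mathbf P[v\in A\mid A_{<v}],\qquad b_v=\mathbf P[v\in A\mid A_{<v},Y'],\qquad p_v=\mathbf P[v\in L\mid A_{<v},Y'].$$
Then $H(A)=\sum_v\mathbf EH_2(a_v)$ and $H(A\mid Y')=\sum_v\mathbf EH_2(b_v)$. Let $\mathcal C=\{v:a_v\ge\alpha\}$ be the set of likely vertices. For $\delta\le1/2$, (4.1) gives $\mathbf P[v\in L\mid A_{<v}]\ge a_v/2$. From (4.3), Jensen's inequality and the formula for $H(A)$, we obtain
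$$\sum_v\mathbf Ep_v^2\le C_\theta\Sigma,\qquad\mathbf E|\mathcal C|\le\frac{4C_\theta}{\alpha^2}\Sigma,\qquad M:=\mathbf E|A\setminus\mathcal C|\le\frac{\Sigma}{\log(1/\alpha)}.\tag{4.4}$$

*Step 2: unlikely vertices.* Since $H_2(b)\le b(1+\log(1/b))$,
$$\mathbf E\sum_{v\notin\mathcal C}H_2(b_v)\le M+\mathbf E\sum_{v\in A\setminus\mathcal C}\log\frac1{b_v}.$$
For $R\ge1$ we have, almost surely on $\{v\in A\}$,
$$\log\frac1{b_v}\le2\cdot\mathbf 1_{v\in L}\log\frac1{p_v}+\Big(\log R+\frac{p_v^2}{Rb_v}\Big)+\mathbf 1_{v\notin L}\log\frac1{a_v}+\frac{a_v}{b_v}.$$
Indeed, the first two terms suffice when $v\in L$, and the last two when $v\notin L$.

Sum over $v\in A\setminus\mathcal C$ and take expectations. The second term contributes at most $M\log R+C_\theta\Sigma/R$. The third contributes at most $\delta H(A)$, by (4.1). The fourth contributes at most $M$.

For the first term, condition on $(A_{<v},Y')$. Apply (3.2) to the laws of $\zeta$ with and without the further condition $v\in A$, using the function $\mathbf 1_{v\in L}\log(1/p_v)$, whose exponential has mean at most $2$. Multiplying by $b_v\mathbf 1_{v\notin\mathcal C}$ and averaging gives
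$$\mathbf E\Big[\mathbf 1_{v\in(A\cap L)\setminus\mathcal C}\log\frac1{p_v}\Big]\le I(\mathbf 1_{v\in A};\zeta\mid A_{<v},Y')+\mathbf P[v\in A\setminus\mathcal C]\log2 .$$
These informations sum to $I(A;\zeta\mid Y')$. Taking $R$ large, then $\alpha$ small, and $\delta\le\varepsilon$, we conclude from (4.4) that
$$\mathbf E\sum_{v\notin\mathcal C}H_2(b_v)\le2I(A;\zeta\mid Y')+3\varepsilon\Sigma.\tag{4.5}$$

*Step 3: a description of the field on $\mathcal C$.* Put $s=K/(2\sigma)$, and for $\lambda\in\mathbf Z^V$ let
$$\Psi(\lambda)=s\sum_v\lambda_v\zeta_v-\frac{s^2}2\sum_{u,v}\lambda_u\lambda_vZ(u,v).$$
Start from $\lambda=0$ and visit the vertices of $\mathcal C$ in order. At $v$, choose $\lambda_v\in\mathbf Z$ to maximize $\Psi(\lambda)-K^2|\lambda_v|/8$, with the other coordinates held fixed and ties broken by a fixed rule. Comparison with $\lambda_v=0$ shows that the final vector satisfies $\Psi(\lambda)\ge K^2\|\lambda\|_1/8$. Comparison with $\lambda_v\pm1$ shows that
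$$|\zeta_v-g_v|\le K\sigma/2\quad\text{for } v\in\mathcal C,\qquad\text{where } g_v=s\sum_{u\le v}\lambda_uZ(u,v).$$
Hence $B=\{v\in\mathcal C:g_v\ge h-K\sigma/2\}$ satisfies
$$\mathcal C\cap\{\zeta\ge h\}\subseteq B\subseteq L .$$

Under $\gamma$, the variable $e^{\Psi(\lambda')}$ has mean one for each fixed $\lambda'$. Also $\sum_{j\in\mathbf Z}e^{-|j|}<e$, and $\mathcal C$ is determined by $A$. Applying (3.2) given $A$ to $\max_{\lambda'\in\mathbf Z^{\mathcal C}}(\Psi(\lambda')-\|\lambda'\|_1)$, we get
$$(K^2/8-1)\,\mathbf E\|\lambda\|_1\le D+\mathbf E|\mathcal C|.$$

Let $e_v=\mathbf 1\{v\in(A\cap\mathcal C)\setminus B\}$, so that $\mathbf E\sum_ve_v\le\delta\,\mathbf E|\mathcal C|$ by (4.1). The pair $F_v=(\lambda_v,e_v)$ vanishes off $\mathcal C$. For $\kappa\ge1$, Gibbs' inequality shows that an integer random variable $W$ has entropy at most $\kappa\mathbf E|W|+4e^{-\kappa}$. Therefore
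$$J:=\sum_vH(F_v\mid\mathbf 1_{v\in\mathcal C})\le\kappa\big(\mathbf E\|\lambda\|_1+\delta\,\mathbf E|\mathcal C|\big)+8e^{-\kappa}\mathbf E|\mathcal C|\le\varepsilon\Sigma.$$
The last inequality follows from (4.4) if we take $\kappa$ large, then $K_0$ large and $\delta$ small.

*Step 4: likely vertices.* For each $v$ in order, reveal $F_v$ and then $\mathbf 1_{v\in A}$. Just before $\mathbf 1_{v\in A}$ is revealed, we know whether $v\in\mathcal C$ and whether $v\in B$. If $v\in\mathcal C\setminus B$, we already know $\mathbf 1_{v\in A}=e_v$. The chain rule thus gives
$$H(A)\le J+\mathbf E\sum_{v\notin\mathcal C}H_2(a_v)+\mathbf E|B|\log2 .$$
By concavity of $H_2$, it follows that
$$\mathbf E\sum_{v\in\mathcal C}H_2(b_v)\le\mathbf E\sum_{v\in\mathcal C}H_2(a_v)\le J+\mathbf E|B|\log2.\tag{4.6}$$

The set $B$ is determined by $(A,\lambda)$ and is contained in $L$. So, given $(A,\lambda,O)$, the coordinates of $Y$ in $B\cap O$ are independent with mean $\theta$. Writing $\nu_O$ for the uniform law on $\{\pm1\}^O$, we deduce
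$$\theta k(\theta)\,\mathbf E|B|\le\mathbf E\,\mathrm{KL}\big(\operatorname{law}(Y|_O\mid A,\lambda,O)\,\|\,\nu_O\big)\le I(A,\lambda;Y')+D_Y\le I(A;Y')+J+D_Y.\tag{4.7}$$
The last step uses $H(\lambda\mid A)\le J$. Combining (4.5)–(4.7),
$$H(A)=I(A;Y')+H(A\mid Y')\le2I(A;Y')+2I(A;\zeta\mid Y')+D_Y+O(\varepsilon)\Sigma.$$
By (4.2), this is the required bound. ∎

## 5. Total variation bounds

### 5.1. Lower bound

**Proposition 5.1.** *Let $t/T_{\rm hit}\to\infty$. Suppose that there are starting points $x$ and weight systems $w$ with $\liminf_n\mathbf P_x[\tau_w>t]>0$. Then for every $\delta\in(0,1)$,*
$$\operatorname{tv}\big(\{\eta\ge(1-\delta)\sqrt{2t}\}\big)\to1 .$$

*Proof.* Suppose not. Along a subsequence, for some $c>0$, this distance is at most $1-c$ while $\mathbf P_x[w[\mathcal L(t)]\ge1]\ge c$. Let $\mathcal G$ be given by Lemma 3.4 for this level set.

Take the coupling of Lemma 3.3(2), with $\delta/8$ in place of $\delta$, and let $\mathcal E$ be the event described there. If $w[\mathcal L(t)]\ge1$, use fresh randomness to choose $A\subseteq\mathcal L(t)$ with probability $w_A/w[\mathcal L(t)]$. Otherwise set $A=\emptyset$. Let $\eta''$ be a further independent free field, and put
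$$\rho=1-\delta/8,\qquad\zeta=\rho\eta+\sqrt{1-\rho^2}\,\eta'',\qquad L=\{\zeta\ge(1-\delta)\sqrt{2t}\}.$$
Then $\zeta$ has the law $\gamma$ of the free field, and $A$ is independent of $(\eta',\eta'')$.

For $a\ne\emptyset$, let $q_a(\eta)=\mathbf P[A=a\mid\eta]\le w_a$ and $r_a(\zeta)=\mathbf P[A=a\mid\zeta]=P_\rho q_a(\zeta)$. The numbers $m_a=\frac12(\mathbf P[A=a]+w_a^2)$ have sum at most one. With $s=1+\rho^2<2$, hypercontractivity gives
$$\|r_a\|_2^2\le\big(w_a^{s-1}\mathbf P[A=a]\big)^{2/s}\le(2m_a)^{1+1/s}.$$
Consequently,
$$\mathbf E\big[r_A(\zeta)\,m_A^{-1/s};A\ne\emptyset\big]\le4 .$$
Reverse hypercontractivity gives $\mathbf P[A\ne\emptyset,\ L\in\mathcal G]\ge(c^2/2)^{1/(1-\rho)}=:4c_1$. So for large $n$ the event
$$\mathcal F=\mathcal E\cap\big\{A\ne\emptyset,\ L\in\mathcal G,\ r_A(\zeta)\le4m_A^{1/s}/c_1\big\}$$
has probability at least $2c_1$. Delete from $\mathcal F$ all values $a$ of $A$ with $\mathbf P[\mathcal F\mid A=a]<c_1$. What remains has probability at least $c_1$. Let $\mathbf Q$ be the law conditioned on it.

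We apply Proposition 4.1 under $\mathbf Q$, with
$$\sigma^2=T_{\rm hit},\qquad h=(1-\delta/2)\sqrt{2t},\qquad K=\delta\sqrt{2t}/(2\sigma)\to\infty.$$
On $\mathcal E$, each $v\in A$ has $\zeta_v\ge(1-\delta/4)\sqrt{2t}-|\eta'_v|-|\eta''_v|$. Hence, uniformly over $v\in A$,
$$\mathbf Q[\zeta_v<h\mid A]\le c_1^{-1}\,\mathbf P\big[|\eta'_v|+|\eta''_v|>\delta\sqrt{2t}/4\big]=o(1),\tag{5.1}$$
which verifies (4.1).

Under $\mathbf Q$, the pair $(A,\zeta)$ has density at most $4c_1^{-2}m_a^{1/s}$. So (3.3) gives $D\le(1-1/s)H(A)+O(1)$. Fix $\varepsilon>0$ with $(2+\varepsilon)(1-1/s)<1$. For the corresponding $\theta$, Lemma 3.4 gives $D_Y=O(1)$. Proposition 4.1 now shows that $H(A)=O(1)$, and hence $D=O(1)$.

On the other hand, $A$ is nonempty under $\mathbf Q$. For $v\in A$, the event $\{\zeta_v\ge h\}$ has conditional probability at least $1/2$ by (5.1), and $\gamma$-probability at most $e^{-h^2/(2\sigma^2)}$. Thus $D\ge h^2/(4\sigma^2)-\log2\to\infty$, a contradiction. ∎

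### 5.2. Upper bound

From now on we assume $T_{\rm hit}=o(T_{\rm cov})$. Changing the starting point changes the expected cover time by at most $T_{\rm hit}$. Since the tail of $\tau_{\rm cov}$ is submultiplicative, it follows that
$$\max_x\mathbf E_x\tau_{\rm cov}^2=O(T_{\rm cov}^2).\tag{5.2}$$

**Lemma 5.2.** *If $\sup_{x,w}\mathbf P_x[\tau_w>t]\to0$, then each of $T_{\rm mix}(\varepsilon;G^\diamond)$, $T_*$ and $\frac12T_{\rm cov}$ is at most $t+o(T_{\rm cov})$.*

*Proof.* The bound on $T_*$ follows from $\tau_w\le\tau_{\rm cov}$, (5.2) and Cauchy–Schwarz.

Fix a starting point $x$. By symmetry, we may start with all lamps off. Take $\psi$ from Lemma 3.2 for $\mathcal L(t)$, and put $c_A=\mathbf E_x[\psi(\mathcal L(t));A\subseteq\mathcal L(t)]$. Choose integers $s$ with $T_{\rm hit}\ll s\ll T_{\rm cov}$, and let
$$\Xi=\psi(\mathcal L(t))\min\Big\{1,\frac{\pi(X(t+2s))}{p^s(X(t+s),X(t+2s))}\Big\}.$$
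The mixing time of $X$ is $O(T_{\rm hit})$ [13, Theorem 10.14], so $\mathbf E_x\Xi=1-o(1)$. Define
$$c_A(y)=\mathbf E_x\big[\Xi;\ A\subseteq\mathcal L(t+2s),\ X(t+2s)=y\big].$$
A given vertex is missed during $[t,t+s]$ with conditional probability at most $T_{\rm hit}/s$. Hence
$$c_\emptyset(y)\le\pi(y),\qquad c_A(y)\le\pi(y)\,c_A\,T_{\rm hit}/s\quad\text{for } A\ne\emptyset .$$
By (3.5) and Parseval's identity, the $\Xi$-weighted law of the lamplighter at time $t+2s$ is within $\ell^1$ distance $T_{\rm hit}/s$ of $\nu\times c_\emptyset(\cdot)$. The latter measure is dominated by $\nu\times\pi$ and has mass $1-o(1)$. All estimates are uniform in $x$, so the bound on the mixing time follows.

Finally, run $X$ for $t$ steps, wait until it is at $x$, and run it for $t$ more steps. The two stretches leave independent uncovered sets $L,L'$, and
$$\mathbf E\big[\psi(L)\psi(L')\,|L\cap L'|\big]=\sum_vc_{\{v\}}^2\le1.$$
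Visiting the points of $L\cap L'$ one at a time gives $\mathbf E_x[\psi(L)\psi(L')\tau_{\rm cov}]\le2t+2T_{\rm hit}$. By (5.2), removing the factor $\psi(L)\psi(L')$ costs $o(T_{\rm cov})$. ∎

### 5.3. Proof of Theorem 1.1

Fix $\delta\in(0,1)$, and note that $\Lambda\ge0$. Let $t_+$ be the least integer with
$$(1-\delta)\sqrt{2t_+}\ge\Lambda+\delta\sqrt{T_{\rm cov}}.$$
By (3.1) and Lemma 3.2, $\operatorname{tv}(\{\eta\ge(1-\delta)\sqrt{2t_+}\})\le\frac12+o(1)$. Proposition 5.1, applied along subsequences, forces $\sup_{x,w}\mathbf P_x[\tau_w>t_+]\to0$. Apply Lemma 5.2 and let $\delta\to0$. We obtain first $\Lambda^2\ge(1-o(1))T_{\rm cov}$, and then
$$\max\{T_{\rm mix}(\varepsilon;G^\diamond),T_*\}\le(1+o(1))\Lambda^2/2 .$$

For the reverse inequality, choose $w$ with $\mathbf Eh_w\ge(1-o(1))\Lambda$, and let $t_-=\lfloor(1-\delta)^2\Lambda^2/2\rfloor$. By (3.1), $h_w(\eta)\ge(1+\delta)\sqrt{2t_-}$ whp. Lemma 3.3(1) gives $\mathbf P_x[\tau_w>t_-]\to1$ uniformly in $x$, so $T_*\ge(1-o(1))t_-$.

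Proposition 5.1 also gives $\operatorname{tv}(\{\eta\ge(1-\delta)\sqrt{2t_-}\})\to1$. By Lemma 3.3(1), this level set is whp contained in $\mathcal L(t')$, where $t'=\lfloor(1-\delta)^4t_-\rfloor$. Lemma 3.1 shows that $\operatorname{tv}(\mathcal L(t'))\to1$. Thus $T_{\rm mix}(\varepsilon;G^\diamond)>t'$ for large $n$. Letting $\delta\to0$ proves the asymptotic identities. The last assertion of the theorem follows from $\Lambda^2\ge(1-o(1))T_{\rm cov}$ and $T_*\le T_{\rm cov}$. ∎

## 6. The threshold in terms of hitting times

### 6.1. Geometry of balls

Put $N=\log|V|$. Since $T_{\rm cov}\le(1+N)T_{\rm hit}$ by Matthews' bound, $N\to\infty$. We take $T_{\rm hit}$ as the unit of time, so $Z$ and $\Gamma_m$ are divided by $T_{\rm hit}$, and $\eta$ and $\Lambda$ by its square root. With $c(x,y)=T_{\rm hit}\pi(x)p(x,y)$, set
$$\Delta g(x)=\sum_yc(x,y)(g(x)-g(y)),\qquad\langle f,g\rangle=\sum_xf(x)\Delta g(x),\qquad\|f\|^2=\langle f,f\rangle.$$
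Write $Z_x=Z(x,\cdot)$ and $z_x=Z(x,x)$. Then
$$-1\le Z_x\le z_x\le1,\qquad\pi(Z_x)=0,\qquad\Delta Z_x=\delta_x-\pi,\qquad\langle f,Z_x\rangle=f(x)-\pi(f).$$
The field $\eta$ is a standard Gaussian vector in the Hilbert space $\{f:\pi(f)=0\}$.

It is convenient to index balls by the level of Green's function. Let
$$S(x,q)=\{y:Z(x,y)\ge q\}=B(x,z_x-q),\qquad v_x(q)=|U\cap S(x,q)|.$$
Then $y\in S(x,q)$ if and only if $x\in S(y,q)$. Put $\Theta_m=\sqrt{2\Gamma_m}$. By a change of variables, $\Theta_m(x,U)$ is the supremum of $\int\beta$ over $\beta\ge0$ supported in $[-1,z_x]$ such that
$$\int_{-\infty}^q\beta^2\le2\log\frac{|U|}{v_x(q)}\qquad\text{for all } q\le z_x,\tag{6.1}$$
$$\int_q^\infty\beta^2\le\log v_x(q)\qquad\text{for some $q$ with }|S(x,q)|\ge m.\tag{6.2}$$
For $\beta\in L^2[-1,z_x]$, and for $x,y\in V$, define
$$f_{x,\beta}=\int\beta(q)\mathbf 1_{S(x,q)}\,dq,\qquad d_q(x,y)=\|Z_x\wedge q-Z_y\wedge q\|_\infty .$$
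Note that $\int_s^{s'}\mathbf 1_{S(x,q)}\,dq=Z_x\wedge s'-Z_x\wedge s$.

**Lemma 6.1.** *We have $\|f_{x,\beta}\|^2\le\int\beta^2$ and $\|\Delta(Z_x\wedge q)\|_1\le2$. For $s\le q$, we have $\|Z_x\wedge s-Z_y\wedge s\|^2\le4d_q(x,y)$.*

*Proof.* Cauchy–Schwarz on each edge gives $\|f_{x,\beta}\|^2\le\langle f_{x,\beta^2},Z_x\rangle\le\int\beta^2$. The function $\Delta(Z_x\wedge q)$ is nonnegative where $Z_x\ge q$, and is at least $\Delta Z_x\ge-\pi$ elsewhere. It sums to zero, which gives the second claim. The third follows from $\|f\|^2\le\|f\|_\infty\|\Delta f\|_1$ and $d_s\le d_q$. ∎

**Lemma 6.2.** *For each $\varepsilon>0$ there is $K=K(\varepsilon)$ such that the following hold for every graph, every $U\subseteq V$ and every $q$.*

1. *For each $z\in V$, $\ \sum_{x\in U\cap S(z,q)}1/v_x(q-\varepsilon)\le K$.*
2. *For each $k\ge1$, the set $\{x\in U:v_x(q)\ge k\}$ can be partitioned into at most $K|U|/k$ cells of $d_q$-diameter at most $\varepsilon$.*

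*Proof.* Call a set *separated* if its points are at pairwise $d_q$-distance greater than $\varepsilon/2$. We first show that separated subsets of $S(z,q)$ have size bounded in terms of $\varepsilon$.

Fix an integer $j$ with $5/\sqrt j+3/j\le\varepsilon/2$. By Ramsey's theorem, any sufficiently large subset of $S(z,q)$ contains points $y_1,\dots,y_j$ such that, for some $s\ge-1$, $Z(y_a,y_b)\in[s,s+1/j]$ whenever $a\ne b$. The average $\bar Z=j^{-1}\sum_aZ_{y_a}$ then satisfies $\|\bar Z\|^2\le s+3/j$.

Suppose that $Z_x\ge u$ at every $y_a$, and let $f=Z_x\wedge u$. Then
$$\|f\|^2\le\langle f,Z_x\rangle=u-\pi(f)=\langle f,\bar Z\rangle,$$
and $\pi(f)\le0$. Hence
$$\|Z_x\wedge u-\bar Z\|^2\le s+3/j-u .$$
Taking $(x,u)=(z,q)$ gives $q\le s+3/j$. Taking $(x,u)=(y_1,s)$ and $(y_2,s)$ shows that $F=Z_{y_1}\wedge s-Z_{y_2}\wedge s$ has $\|F\|\le2\sqrt{3/j}$. Since $F(y_1)=0$ and $\|Z_y-Z_{y_1}\|^2\le2$ for all $y$, we get $\|F\|_\infty\le5/\sqrt j$. So $d_q(y_1,y_2)\le5/\sqrt j+3/j\le\varepsilon/2$, and the set is not separated. Let $K$ be the resulting bound on the size of separated subsets.

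It follows that $S(z,q)$ splits into at most $K$ cells of $d_q$-diameter at most $\varepsilon$. If $x,y$ share a cell, then evaluating at $x$ and using $z_x\ge q$ gives $Z(x,y)\ge q-\varepsilon$. So each cell contributes at most one to the sum in (1).

For (2), take a maximal separated subset $W$ of the given set. Each $z\in U$ belongs to $S(x,q)$ for at most $K$ points $x\in W$. Therefore $k|W|\le K|U|$. ∎

In the next two subsections $1/\varepsilon$ is an integer, and the *grid* is $\varepsilon\mathbf Z\cap[-1,1]$. Constants $C$ may depend on $\varepsilon$.

### 6.2. Lower bound

**Lemma 6.3.** *If $m/N\to\infty$, then $\Lambda\ge\Theta_m(G)-o(\sqrt N)$.*

*Proof.* Write $\Theta=\Theta_m(G)$. Fix a small $\delta$ with $1/\delta$ an integer, and take $\varepsilon=\delta^4$. Constants in $O(\cdot)$ are absolute in this proof.

*Step 1: choice of profiles.* Choose $U$ and $U'\subseteq U$ with $|U'|\ge|U|/2$ such that $\Theta_m(x,U)\ge\Theta$ on $U'$. For $x\in U'$, take a function of integral at least $\Theta-1$ that satisfies (6.1), and satisfies (6.2) at some $q_x\ge-1$. Its square has integral at most $2N$. Modify it in four steps: cap it at $\sqrt N/\delta$, set it to zero on the grid intervals containing $q_x$ or $z_x$, average it over each grid interval, and multiply it by $1-\sqrt\delta$. Then round $q_x$ down to the grid. The resulting function $\beta_x$ satisfies (6.1) at grid points, and
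$$\int\beta_x\ge\Theta-O(\sqrt{\delta N}),\qquad\int_{q_x}^\infty\beta_x^2\le(1-\sqrt\delta)\log v_x(q_x),\qquad|S(x,q_x)|\ge m.\tag{6.3}$$

Let $f_x=f_{x,\beta_x}$. Write $f_x=f_x^{<q}+f_x^{>q}$ by splitting the defining integral at $q$, and put $E_x(q)=\frac12\int_{-\infty}^q\beta_x^2$. Since $E_x(q+\varepsilon)-E_x(q-\varepsilon)\le\delta^2N$, (6.1) and Lemma 6.2(1) give, for every $z$ and every grid point $q$,
$$\sum_{x\in U'\cap S(z,q)}e^{E_x(q+\varepsilon)}\le C|U|e^{\delta^2N}.\tag{6.4}$$

Average (6.4) over $z\sim\pi$. By Markov's inequality, all but $o(|U|)$ points $x\in U'$ satisfy $\pi(S(x,q))e^{E_x(q+\varepsilon)}\le Ne^{\delta^2N}$ at every grid point. For such $x$, we have $\pi(S(x,s))\le Ne^{-\delta^2N}$ whenever $E_x(s)\ge2\delta^2N$. Cauchy–Schwarz on the remaining range of $s$ then gives
$$\pi(f_x)=\int\beta_x(s)\,\pi(S(x,s))\,ds\le3\delta\sqrt N .$$
By the pigeonhole principle, there is a set $U''$ of such points, with $|U''|\ge|U|/(CN)$, on which
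$$q_x=q_*,\qquad k\le v_x(q_*)<2k,\qquad\|\beta_x-\beta_y\|_\infty\le\delta^3\sqrt N$$
for some grid point $q_*$ and some integer $k\ge1$.

*Step 2: a second moment estimate.* Let $M_x=\exp(\langle\eta,f_x\rangle-\|f_x\|^2/2)$. Let $\mathcal A_x$ be the event that both of the following hold:

- $\langle\eta-f_x,f_x^{<q}\rangle$ and $\langle\eta-f_x,f_x^{>q}\rangle$ are at most $\delta^2N$ for all grid points $q$;
- $\eta\ge f_x-4\delta\sqrt N$ at $x$ and on at least half of $S(x,q_*)$.

Weighting by $M_x$ shifts $\eta$ by $f_x-\pi(f_x)$. Hence
$$W=\frac1{|U''|}\sum_{x\in U''}M_x\mathbf 1_{\mathcal A_x}$$
has mean $1-o(1)$. If $(f',f'')$ is $(f_x^{<q},f_x^{>q})$ in either order, then on $\mathcal A_x$,
$$M_x\le\exp\big(\langle\eta,f'\rangle-\tfrac12\|f'\|^2\big)\exp\big(\tfrac12\|f''\|^2+\delta^2N\big).\tag{6.5}$$

Let $q(x,y)$ be the least grid point $q$ with $\langle f_y,f_x^{>q}\rangle\le\delta^2N$. Using (6.5) with $f'=f_x^{>q(x,y)}$, and then Lemma 6.1, we get
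$$\mathbf E[M_xM_y;\mathcal A_x]\le\exp\big(E_x(q(x,y))+2\delta^2N\big).$$
If $q(x,y)=-1$, then $E_x(q(x,y))=0$. If $q(x,y)=q>-1$, then
$$\delta^2N<\langle f_y,f_x^{>q-\varepsilon}\rangle\le C\sqrt N\sum_{z\in S(x,q-\varepsilon)}|\Delta f_y(z)|.$$
By Lemma 6.1, $\|\Delta f_y\|_1\le C\sqrt N$. Exchanging the sums over $x$ and $z$ and applying (6.4), we find that
$$\sum_{x\in U''}e^{E_x(q(x,y))}\le C|U|e^{\delta^2N}\qquad\text{for each } y\in U''.$$
So $\mathbf EW^2\le CNe^{3\delta^2N}$. The Paley–Zygmund inequality gives $\mathbf P[W\ge1/2]\ge e^{-4\delta^2N}$ for large $n$.

*Step 3: a set with many high points.* We claim that there are a deterministic family $\mathcal S$ of at most $|V|$ nonempty sets, a level $h=\Theta-O(\sqrt{\delta N})$ and a number $\omega\to\infty$ such that, with probability at least $\frac12e^{-4\delta^2N}$,
$$|S\cap\{\eta\ge h\}|\ge\omega\sqrt{|S|N}\qquad\text{for some } S\in\mathcal S.\tag{6.6}$$

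Suppose first that $k\le e^{\delta N}$. By (6.3) and Cauchy–Schwarz, $f_x\ge\Theta-O(\sqrt{\delta N})$ on $S(x,q_*)$. These balls have size at least $m$, and some $\mathcal A_x$ occurs when $W>0$. So they form a suitable family, with $\omega=\frac12\sqrt{m/N}$.

Suppose next that $k>e^{\delta N}$. By Lemmas 6.1 and 6.2(2), we can partition $U''$ into at most $C|U|/k$ cells within which
$$\|f_x^{<q_*}-f_y^{<q_*}\|\le\delta^2\sqrt N.$$
After subdividing, we may assume that each cell has size at most $k$. Let $\mathcal S$ be the family of cells. Choose a representative in each cell, and write $x'$ for the representative of $x$.

Define $M'_x$ like $M_x$, with $f_x^{<q_*}$ in place of $f_x$. By Gaussian tails and Markov's inequality, outside an event of probability at most $2e^{-N}+Ce^{-5\delta^2N}$,
$$M'_x\le e^{4\delta^2N}M'_{x'}\ \text{ for all } x\in U'',\qquad\sum_{\text{representatives }x'}M'_{x'}\le e^{5\delta^2N}|U|/k .$$
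By (6.3) and (6.5), on $\mathcal A_x$ we have $M_x\le M'_x(2k)^{(1-\sqrt\delta)/2}e^{\delta^2N}$. So if also $W\ge1/2$, some cell contains at least
$$k^{(1+\sqrt\delta)/2}e^{-11\delta^2N}\ge N\sqrt k$$
points $x$ for which $\mathcal A_x$ occurs. Here we used that $\delta$ is small and $n$ is large. Each such point has $\eta_x\ge\Theta-O(\sqrt{\delta N})$. This proves the claim, with $\omega=\sqrt N$.

*Step 4: the test.* The largest $h$ for which (6.6) holds is a 1-Lipschitz function of $\eta$. By (3.1), (6.6) therefore holds whp at the level $h'=h-4\delta\sqrt N$. Consider the event that $\sum_{v\in S}\xi_v\ge\frac\omega2\sqrt{|S|N}$ for some $S\in\mathcal S$. By Hoeffding's inequality, it has probability $o(1)$ under $\nu$ and $1-o(1)$ under $\mathbf E\mu_{\{\eta\ge h'\}}$.

So $\operatorname{tv}(\{\eta\ge h'\})\to1$, and Lemma 3.2 provides $w$ with $\mathbf P[h_w\ge h']>1/4$. By (3.1), $\Lambda\ge h'-2$. Now let $\delta\to0$. ∎

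### 6.3. Upper bound

Let $m=o(N)$. Let $W_1,\dots,W_\ell$ be a partition of $V$ with $\ell\le2N+1$, and let $U_i\supseteq W_i$. For $x\in W_i$, write $U(x)=U_i$ and define $v_x$ using this set. Put $\Theta=\max_x\Theta_m(x,U(x))$. We will show that $\Lambda\le\Theta+o(\sqrt N)$. Fix $\varepsilon\le1/32$.

For $f:V\to\mathbf R$, let $\beta_x^f$ be the function on $[-1,z_x]$ that is constant on grid intervals and satisfies
$$\int\beta_x^f\,\beta=\langle f,f_{x,\beta}\rangle$$
for every such step function $\beta$. We extend it by zero. It is linear in $f$, and taking $\beta=1$ gives $\int\beta_x^f=f(x)-\pi(f)$.

Let $\mathcal E_z(f)=\sum_yc(z,y)(f(z)-f(y))^2$, so that $\sum_z\mathcal E_z(f)=2\|f\|^2$. For a grid point $q$, take $\beta=\beta_x^f\mathbf 1_{(q,\infty)}$. Then $f_{x,\beta}$ vanishes off $S(x,q)$, so Cauchy–Schwarz and Lemma 6.1 give
$$\int_q^\infty(\beta_x^f)^2\le\min\Big\{\|f\|^2,\ \sum_{z\in S(x,q)}\mathcal E_z(f)\Big\}.\tag{6.7}$$

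Let $\mathcal K$ be the closed convex set of $f$ with $\pi(f)=0$ such that, for all $x$ and all grid points $q\le z_x$,
$$\int(\beta_x^f)^2\le3N,\qquad\int_{-1}^q(\beta_x^f)^2\le2\log\frac{|U(x)|}{v_x(q)}+\varepsilon N .$$

**Lemma 6.4.** *We have $\eta\in\mathcal K$ whp.*

*Proof.* By Lemma 6.1, $\beta_x^\eta$ is a centered Gaussian vector of dimension at most $2/\varepsilon$, with covariance at most the identity. So for $0\le u\le3N$ and every $q$,
$$\mathbf P\Big[\int_{-1}^q(\beta_x^\eta)^2\ge u\Big]\le CN^{1/\varepsilon}e^{-u/2}.$$
A union bound gives the first condition.

For the second, fix $i$, $q$ and a power of two $k$, and consider the $x\in W_i$ with $k\le v_x(q)<2k$. By Lemma 6.2(2), they split into at most $C|U_i|/k$ cells of $d_q$-diameter at most $\varepsilon'$, where $\varepsilon'$ will depend only on $\varepsilon$. Choose a representative $x'$ of each cell. Whp, simultaneously for all $i,q,k$, every representative satisfies
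$$\int_{-1}^q(\beta_{x'}^\eta)^2\le2\log(|U_i|/k)+\varepsilon N/2 .$$
For $x$ in the cell of $x'$, each value of $\beta_x^\eta-\beta_{x'}^\eta$ on $[-1,q]$ is Gaussian with variance at most $16\varepsilon'/\varepsilon^2$, by Lemma 6.1. There are at most $C|V|$ such values in total. So whp they are all at most $8\sqrt{\varepsilon'N}/\varepsilon$ in absolute value. For small $\varepsilon'$, the second condition follows by the triangle inequality. ∎

Put $h=\Theta+7\sqrt{\varepsilon N}$ and $\kappa=1-\varepsilon/8$. For $g:V\to\mathbf R$, let
$$\operatorname{cost}_x(g)=\inf\{\|f-g\|^2:f\in\mathcal K,\ f(x)\ge h\}\in[0,\infty].$$

**Lemma 6.5.** *There is a positive sequence $\delta_n\to0$ such that, for all $g$,*
$$\sum_xe^{-\kappa\operatorname{cost}_x(g)}\le\delta_n(1+\|g\|^2).$$

*Proof.* Suppose that $f\in\mathcal K$ and $f(x)\ge h$, and let $q$ be a grid point with $|S(x,q-2\varepsilon)|\ge m$. We claim that
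$$\int_q^\infty(\beta_x^f)^2\ge\log v_x(q-2\varepsilon)+\varepsilon N.\tag{6.8}$$
If not, define $\beta(s)=|\beta_x^f(s-\varepsilon)|$ for $s\le z_x$ outside $[q-2\varepsilon,q+\varepsilon]$, and $\beta(s)=0$ otherwise. By Cauchy–Schwarz, $\int\beta\ge h-\sqrt{12\varepsilon N}$. Because of the shift by $\varepsilon$, this function satisfies (6.1) at every level, and (6.2) at $q-2\varepsilon$, each up to an additive error $\varepsilon N$.

Remove an initial and a final piece of $\beta$, each carrying $\varepsilon N$ of $\int\beta^2$, or all that is available. Both conditions then hold exactly, and the integral falls by at most $2\sqrt{2\varepsilon N}$. Since $\sqrt{12}+2\sqrt2<7$, the integral still exceeds $\Theta$. This contradiction proves (6.8).

Given $g$, let $q_x$ be the least grid point with $\int_{q_x}^\infty(\beta_x^g)^2\le\varepsilon^3N$. If $|S(x,q_x-2\varepsilon)|\ge m$, then (6.8), and (6.7) applied to $f-g$, give
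$$\operatorname{cost}_x(g)\ge\Big(\sqrt{\log v_x(q_x-2\varepsilon)+\varepsilon N}-\sqrt{\varepsilon^3N}\Big)^2\ge\log v_x(q_x-2\varepsilon)+\frac{\varepsilon N}2 .$$
In this case
$$e^{-\kappa\operatorname{cost}_x(g)}\le\frac{e^{-\varepsilon N/4}}{v_x(q_x-2\varepsilon)}.$$
Otherwise we use the trivial bound $e^{-\kappa\operatorname{cost}_x(g)}\le1\le m/|S(x,q_x-2\varepsilon)|$.

Points with $q_x=-1$ fall in the first case, with $v_x(q_x-2\varepsilon)=|U(x)|$. They contribute at most $\ell e^{-\varepsilon N/4}$ in total. If $q_x=q>-1$, then (6.7) gives $\varepsilon^3N<\sum_{z\in S(x,q-\varepsilon)}\mathcal E_z(g)$. By the symmetry of $Z$, these points contribute at most
$$\sum_q\sum_z\frac{\mathcal E_z(g)}{\varepsilon^3N}\sum_{x\in S(z,q-\varepsilon)}\Big(\frac{e^{-\varepsilon N/4}}{v_x(q-2\varepsilon)}+\frac m{|S(x,q-2\varepsilon)|}\Big)\le C\,\frac{\ell e^{-\varepsilon N/4}+m}{N}\,\|g\|^2 .$$
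Here we applied Lemma 6.2(1) to each $U_i$ and to $V$. Since $m=o(N)$, the lemma follows. ∎

**Lemma 6.6.** *We have $\Lambda\le\Theta+o(\sqrt N)$.*

*Proof.* Suppose that, along a subsequence, some $w$ has $\mathbf P[h_w\ge h]\ge1/4$. Condition on $\{h_w\ge h,\ \eta\in\mathcal K\}$, which has probability at least $1/5$ for large $n$. Then sample $A\subseteq\{\eta\ge h\}$ with probability proportional to $w_A$. Expectations below refer to this law.

The pair $(A,\eta)$ has density at most $5(w_a^2)^{1/2}$. Let $g=\mathbf E[\eta\mid A]$. Applying (3.2) given $A$ to the linear function $\langle g,\cdot\rangle$, and then (3.3), we get
$$\mathbf E\|g\|^2\le H(A)+2\log5.\tag{6.9}$$

List $A$ in uniformly random order as $x_1,\dots,x_{|A|}$, and let all later entries be a stop symbol. The list has entropy $H(A)+\mathbf E\log|A|!$. The martingale $g_j=\mathbf E[\eta\mid x_1,\dots,x_j]$ ends at $g$. It takes values in $\mathcal K$ by convexity, and $g_j(x_j)\ge h$ for $j\le|A|$. Hence
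$$\operatorname{cost}_{x_j}(g_{j-1})\le\|g_j-g_{j-1}\|^2\qquad\text{for } j\le|A|.$$

Given a past that contains no stop symbol, assign weight $1/2$ to stopping at step $j$, and assign to the vertex $x$ the weight
$$\frac{e^{-\kappa\operatorname{cost}_x(g_{j-1})}}{2\delta_n(1+\|g_{j-1}\|^2)}.$$
These weights sum to at most one, by Lemma 6.5. With $R=2\delta_n(1+\max_j\|g_j\|^2)$, Gibbs' inequality gives
$$H(A)\le\log2+\kappa\,\mathbf E\sum_j\|g_j-g_{j-1}\|^2+\mathbf E\log\frac{R^{|A|}}{|A|!}.$$
Now use the orthogonality of martingale increments, the bound $R^k/k!\le e^R$, and Doob's inequality. The result is
$$H(A)\le\log2+2\delta_n+(\kappa+8\delta_n)\,\mathbf E\|g\|^2 .$$
Since $\kappa<1$, this and (6.9) show that $\mathbf E\|g\|^2$ is bounded. But for $x\in A$ we have $\|g\|\ge\langle g,Z_x\rangle=g(x)\ge h\to\infty$, a contradiction.

So for large $n$ every $w$ has $\mathbf P[h_w\ge h]<1/4$, and (3.1) gives $\Lambda\le h+1$. Now let $\varepsilon\to0$. ∎

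### 6.4. Proof of Theorem 1.3

Start with $U_1=V$. As long as $U_i$ is nonempty, define
$$W_i=\{x\in U_i:\Theta_{m_-}(x,U_i)\le\Theta_{m_-}(G)\},\qquad U_{i+1}=U_i\setminus W_i .$$
By the definition of the median, $|W_i|\ge|U_i|/2$. So the process ends after at most $1+\log_2|V|\le2N+1$ steps. Lemmas 6.3 and 6.6 give
$$\Theta_{m_+}(G)-o(\sqrt N)\le\Lambda\le\Theta_{m_-}(G)+o(\sqrt N).$$
Since $\Theta_m=O(\sqrt N)$, squaring and applying Theorem 1.1 proves (1.3).

If $G$ is vertex transitive, then $\Theta_m(x,V)$ does not depend on $x$ and is at most $\Theta_m(G)$. This gives the lower bound in the stated form. For the upper bound, apply Lemma 6.6 with $W_1=U_1=V$.

Finally, suppose that Assumption 1.2 holds. By a diagonal argument, we can choose $m_\pm$ so that $\max_x[r_x(m_+)-r_x(m_-)]=o(1)$ in our units. Suppose that $\beta$ satisfies (1.1), and satisfies (1.2) at some $r\in[r_x(m_-),r_x(m_+))$. Setting $\beta$ to zero on $[r,r_x(m_+)]$ makes it admissible for $m_+$, and lowers its integral by $o(\sqrt N)$. Hence
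$$\Gamma_{m_+}(x,U)\le\Gamma_N(x,U)\le\Gamma_{m_-}(x,U)\le\Gamma_{m_+}(x,U)+o(N),$$
uniformly in $x$ and $U$. By Assumption 1.2(1) and Theorem 1.1, an error $o(N)$ is negligible compared with the mixing time. ∎

## 7. Further questions

1. Can the error in (1.3) be improved to $o(T_{\rm cov})$ for all graphs with concentrated cover time? The parameter $m$ would presumably have to depend on the vertex.
2. Can $T_*(G)$ be approximated within a factor $1+\varepsilon$ in polynomial time?
3. The definition of $T_*$ makes sense for nonreversible chains. Does the first identity in Theorem 1.1 remain true for them?
4. What is the threshold for the giant component of a sparse random graph, or for a supercritical percolation cluster? These graphs contain dangling paths of logarithmic length, so we expect the effect seen in the last example of Section 2 to be relevant.
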